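# Computing the Least Fixed Point of Semidefinite Polynomial Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** A *semidefinite system* is an equation $x=b+Ax+B(x,x)$ in a symmetric matrix $x$, where $b$ is positive semidefinite and the linear map $A$ and the bilinear map $B$ preserve positive semidefiniteness. Its least solution plays the same role for recursive quantum programs as the least solution of a positive polynomial system plays for recursive probabilistic programs, and positive polynomial systems are the diagonal case. Already in that case Newton's method may need exponentially many iterations for one bit.

We show that $i$ bits of the least solution of any semidefinite system can be computed with a number of arithmetic operations polynomial in the size of the system and in $\log i$. No assumption on connectivity or conditioning is needed. It follows that solvability and exact threshold questions can be decided in polynomial time with a PosSLP oracle. Exact and almost-sure termination of quantum pushdown systems are therefore polynomial-time Turing equivalent to PosSLP.

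## 1 Introduction

This paper is about fixed-point equations

$$x=f(x),\qquad f(x)=b+Ax+B(x,x),$$

whose unknown is a real symmetric matrix. The matrix $b$ is positive semidefinite, and $A$ and $B$ send positive semidefinite arguments to positive semidefinite values. If there is a positive semidefinite solution, then there is a least one, denoted by $\mu$.

When all matrices are diagonal, these are the systems of positive polynomials (SPPs) of Esparza, Kiefer and Luttenberger [EKL10], in quadratic normal form. They describe branching processes, stochastic grammars and probabilistic pushdown automata. If the program also acts on a quantum register, probabilities become completely positive maps and the equations become general semidefinite systems.

The problem posed in [EKL10] is how many unit-cost arithmetic operations are needed for $i$ bits of $\mu$. That paper shows that Newton's method always converges, and that it can take exponentially many iterations per bit. Etessami and Yannakakis [EY09] showed that even a crude approximation of $\mu$ is as hard as PosSLP, the problem of deciding whether a division-free straight-line program computes a positive integer. This hardness is no obstacle to a polynomial algorithm in the unit-cost model.

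We give such an algorithm for all semidefinite systems. Its running time is polynomial even in $\log i$, which is enough to answer exact questions about $\mu$. So the lower bound of [EY09] is tight, and it stays tight when a quantum register is added.

The semidefinite order lacks the tools on which the analysis of SPPs rests. Written entry by entry, $f$ has coefficients of both signs. Two matrices have no minimum or maximum. There is no dependency graph: the role of strongly connected components is taken by approximately invariant subspaces, which are not part of the input and may be needed to exponentially many bits. Our algorithm recovers what it needs of them from eigenvalues.

**Related work.** Stewart, Etessami and Yannakakis [SEY15] bounded the number of Newton iterations for arbitrary SPPs. Their bound is exponential in general and polynomial for one-counter automata. The closest precedent of our theorem is [ESY12], which places threshold problems in $\mathrm P^{\mathrm{PosSLP}}$ for SPPs whose coefficients sum to at most one in each equation. That class does not cover pushdown automata. For general SPPs, and for semidefinite systems, the best upper bound we know of in the literature comes from the existential theory of the reals. This gives PSPACE [EY09] and, by recent preprints, the counting hierarchy [Mei26, OAI26]. Recursive quantum Markov chains were introduced in [FYY13], which computes reachable subspaces rather than probabilities.

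Several ingredients are borrowed. Measuring the error against a cone vector comes from [EKL10]. Doubling the Newton step near a singular root is classical [Gri85, GL98]. Combining fast convergence with root separation goes back to [Tiw92, ABKM09]. Dividing a path into few curved and few almost straight parts is in the spirit of [VY96]. Lemma 6.3 is an approximate form of reconstruction from mixed data [ALRS98], and Appendix B uses a standard argument for Bernstein inequalities for rational functions, cf. [BE96].

**Structure of the paper.** §2 fixes the definitions, and §3 states the results and outlines the algorithm. §4 develops a continuous version of Newton's method. §5 shows how to follow it quickly if some directions may be left behind, and §6 shows how to choose these directions. §7 bounds the number of repetitions, and §8 concludes. Two technical proofs are in the appendix.

## 2 Preliminaries

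### 2.1 Notation

Let $\mathbb S$ be the space of real symmetric $k\times k$ matrices and $n=k(k+1)/2$ its dimension. We write $x\le y$ if $y-x$ is positive semidefinite, and $\pm x\le u$ for $-u\le x\le u$. The identity matrix is $I$ and the identity operator is $\mathrm{Id}$. The Frobenius norm of a matrix or multilinear map is $|\cdot|$. A linear map, bilinear map or functional is *positive* if its value is $\ge0$ whenever its arguments are $\ge 0$.

For $u\ge0$, let $\mathbb S_u$ consist of the matrices in $\mathbb S$ whose range lies in the range of $u$. It carries the norm $\|x\|_u=\min\{t\ge 0:\pm x\le tu\}$. We use the same symbol for the induced operator norms. Constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute, and poly denotes a polynomial independent of the input.

**Lemma 2.1.**
1. If $T$ is a positive operator on $\mathbb S_u$, then $\|T\|_u=\|Tu\|_u$.
2. If $B$ is positive and bilinear, $\pm x\le u$ and $\pm y\le v$, then $\pm B(x,y)\le B(u,v)$.
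3. If $w_j\ge0$ and $\sum_jw_j\le u$, then $\sum_j\|w_j\|_u\le k$.

*Proof.* Part 1 is immediate. For part 2, expand $B(u+x,v\pm y)+B(u-x,v\mp y)\ge0$. For part 3, use $\|w_j\|_u\le\operatorname{tr}(u^{-1}w_j)$, with $u$ inverted on its range. ∎

### 2.2 Semidefinite Systems

**Definition 2.2.** A *semidefinite system* is a map $f(x)=b+Ax+B(x,x)$ on $\mathbb S$, where $b\ge0$, $A$ is positive and linear, and $B$ is positive, symmetric and bilinear. It is *feasible* if it has a fixed point $x\ge0$.

Inputs are given by their rational coefficients in binary. The map $f$ is monotone on $\{x\ge0\}$. If $f(y)\le y$ for some $y\ge0$, then the Kleene sequence $f^j(0)$ increases to the least fixed point $\mu$, and $\mu\le y$.

Systems whose unknown is a tuple of complex Hermitian matrices are covered too. Let $\iota$ replace each matrix $X$ by $\begin{pmatrix}\operatorname{Re}X&-\operatorname{Im}X\\ \operatorname{Im}X&\operatorname{Re}X\end{pmatrix}$ and place the results on the diagonal. It has a positive left inverse $\pi$, which sends each diagonal block $\begin{pmatrix}P&Q\\Q^\top&S\end{pmatrix}$ to $\frac12(P+S+\mathrm iQ^\top-\mathrm iQ)$. Then $\iota\circ f\circ\pi$ is a semidefinite system with least fixed point $\iota(\mu)$. Tuples of $1\times1$ matrices give the quadratic SPPs.

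### 2.3 Model of Computation

An *arithmetic machine* performs $+,-,\times,\div$ and comparisons on rationals at unit cost. The problems it decides in polynomial time are those in $\mathrm P^{\mathrm{PosSLP}}$ [ABKM09]. We use the following consequence of quantifier elimination [BPR06, Theorem 14.16] and Cauchy's root bound.

**Fact 2.3.** Let a subset of $\mathbb R$ be defined by a first-order formula with integer polynomials and a bounded number of quantifier blocks. If $s$ bounds the length of the formula and the degrees, then every nonzero boundary point $t$ of the set satisfies $2^{-2^{\mathrm{poly}(s)}}\le|t|\le2^{2^{\mathrm{poly}(s)}}$.

We also recall Kantorovich's estimate for an equation $u=c+Q(u,u)$ with $Q$ symmetric and bilinear. Suppose that $\alpha=\|c\|\,\|Q\|\le1/7$ in some norm. Then there is exactly one solution of norm at most $2\|c\|$, it is nonsingular, and Newton's method started at $0$ converges to it. Indeed, a Newton step replaces $(c,Q)$ by $(GQ(c,c),GQ)$, where $G=(\mathrm{Id}-2Q(c,\cdot))^{-1}$, and replaces $\alpha$ by at most $2\alpha^2$.

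To avoid tracking rounding errors, we describe the algorithm on a *root machine*. This is an arithmetic machine over the reals with two more instructions, each charged by the number of its inputs:

- return the real roots of a nonzero univariate polynomial;
- given $c$ and $Q$ with $|c|\,|Q|\le1/8$, return the solution just described.

A root machine can compute square roots, spectral decompositions and the norms $\|\cdot\|_u$ of matrices exactly.

**Lemma 2.4.** Suppose a root machine runs for at most $S$ steps on a rational input of at most $S$ bits. Then an arithmetic machine can reproduce all its comparisons, and its outputs up to error $2^{-i}$, in $\mathrm{poly}(S,\log i)$ steps.

The proof is in Appendix A.

### 2.4 Stochastic and Quantum Models

A *quantum pushdown system* has finitely many control states and stack symbols, and a register $\mathbb C^D$. Each rule $pX\xrightarrow{\mathcal E}q\alpha$, with $|\alpha|\le2$, is labelled by a completely positive map $\mathcal E$, given by its Choi matrix over $\mathbb Q(\mathrm i)$. For each left side $pX$ the labels sum to a trace-preserving map. This is the pushdown form of the model of [FYY13]. For $D=1$ it is a probabilistic pushdown automaton.

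Let $[pXq]$ be the sum, over all runs from $pX$ to $q$ with empty stack, of the composition of the labels. The *termination probability* from the density matrix $\varrho$ is $\operatorname{tr}([pXq](\varrho))$. Grouping runs by the height of their derivation trees shows that these maps are the least completely positive solution of

$$[pXq]=\sum_{pX\xrightarrow{\mathcal E}rYZ}\ \sum_t\,[tZq]\circ[rYt]\circ\mathcal E+\sum_{pX\xrightarrow{\mathcal E}rY}[rYq]\circ\mathcal E+\sum_{pX\xrightarrow{\mathcal E}q}\mathcal E .$$

A map is completely positive exactly when its Choi matrix is positive semidefinite, and composition preserves this property. So these equations form a feasible semidefinite system.

A second source of examples is binary tree automata with weights of either sign. If $w(t)$ is the vector computed on the tree $t$, then the Gram matrix $\sum_tw(t)w(t)^\top$, when finite, is the least fixed point of a semidefinite system [RBC16].

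## 3 Results and Outline of the Algorithm

**Theorem 3.1.** Given a semidefinite system of bit size $s$ and an integer $i\ge2$, an arithmetic machine can, in $\mathrm{poly}(s,\log i)$ steps, decide whether the system is feasible and, if it is, compute $x$ with $|x-\mu|\le2^{-i}$.

**Corollary 3.2.** Feasibility of semidefinite systems is in $\mathrm P^{\mathrm{PosSLP}}$, and so is exact comparison of a rational linear function of $\mu$ with a rational number. For quantum pushdown systems, deciding whether a termination probability is at least a given rational, and deciding whether it equals $1$, are both polynomial-time Turing equivalent to PosSLP.

The starting point is the equation $x=\frac12+\frac12x^2$. Here the Newton step $h$ is half the error, so moving by $2(1-\sigma)h$ multiplies the error by $\sigma$, however small $\sigma$ is. We call such a move a *jump*.

In a larger system only some directions behave in this way. In the slow family of [EKL10], each component has roughly the square root of the error of the previous one, and only the first can jump. We therefore split the Newton step into an active part, which we follow, and a *frozen* part, which we postpone. The proof has three steps.

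**Theorem 5.3** shows that polynomially many jumps can cover an exponentially long part of the Newton path, provided that a noticeable amount is frozen whenever the path bends.

**Theorem 6.1** shows that, when the system is close to the scalar example in a suitable norm, we can choose what to freeze so that the error in this norm becomes very small. We call this procedure a *phase*. The norm depends on $\mu$ and is not known to the algorithm.

**Theorem 7.1** shows that polynomially many phases suffice. Each phase with limited progress has a witness in $\mathbb S$, and too many phases with similar progress would give $n+1$ linearly independent witnesses.

## 4 Fundamental Properties of the Newton Flow

From here through the proof of Theorem 7.1, $f$ is feasible and all algorithms run on a root machine.

### 4.1 A Nonsingular Target

For $x\ge0$, the range of $f(x)$ depends only on the range of $x$. Hence $f^k(0)$ and $\mu$ have the same range. We restrict $f$ to this range, using an orthonormal basis, and so assume that $\mu$ is positive definite.

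For $0<\varepsilon<1$, let $\nu$ be the least fixed point of $f-\varepsilon b$, and put $d=\mu-\nu$. Comparing Kleene sequences shows that $d$ decreases to $0$ as $\varepsilon\to0$.

Least fixed points are definable with a bounded number of quantifier blocks, and $2^{-2^j}$ is definable by $j$ squarings. So Fact 2.3, applied to the original system, gives $q=\mathrm{poly}(s,\log i)$ such that $\varepsilon=2^{-2^q}$ satisfies

$$\varepsilon I\le\mu\le\varepsilon^{-1}I,\qquad |d|\le2^{-i-2}.$$

We fix this $\varepsilon$, and may assume that $q$ exceeds any given polynomial in $n$. It suffices to find $x$ with $0\le\nu-x\le d$.

Put $r(x)=f(x)-\varepsilon b-x$ and $M(x)=\mathrm{Id}-f'(x)$, where $f'(x)=A+2B(x,\cdot)$. Since $f$ is quadratic,

$$r(x)-r(x')=M\big(\tfrac{x+x'}2\big)(x'-x).\tag{1}$$

**Lemma 4.1.** We have $d\ge\varepsilon\mu$ and $M(\nu)d\ge0$. For $0\le x\le\nu$, the series $M(x)^{-1}=\sum_jf'(x)^j$ converges. In particular, $M(x)^{-1}$ is positive and increases with $x$.

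*Proof.* The map $f-\varepsilon b$ sends $(1-\varepsilon)\mu$ to at most itself, so $\nu\le(1-\varepsilon)\mu$. Expanding $f$ at $\nu$ gives $M(\nu)d=p$, where $p=\varepsilon b+B(d,d)\ge0$. Therefore

$$d\ge\sum_jf'(\nu)^jp\ge\varepsilon^2\sum_jA^j\big(b+B(\mu,\mu)\big)=\varepsilon^2\mu .$$

The last sum equals $\mu$ because it is a point $y\le\mu$ with $f(y)\le y$. Some partial sum $p'$ of the first series is thus positive definite, and $f'(\nu)^jp'\to0$. So the positive operator $f'(\nu)$ has spectral radius below $1$, and the same holds for $f'(x)$. ∎

For $0\le x\le\nu$ we define

$$h(x)=M(x)^{-1}r(x),\quad B_x=M(x)^{-1}B,\quad z(x)=\nu-x,\quad J_x=2B_x(z(x),\cdot),\quad\lambda(x)=\|z(x)\|_d .$$

Thus $h(x)$ is the Newton step, and our goal is $\lambda(x)\le1$. Expanding $f$ gives, with $h=h(x)$ and $z=z(x)$,

$$z=h+B_x(z,z),\qquad \mu-x\ge h+B_x(\mu-x,\mu-x),\qquad r(x)=M(\nu)z+B(z,z).\tag{2}$$

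We also have

$$\mathrm{Id}-J_x=M(x)^{-1}M(\nu),\qquad\text{and hence}\qquad J_xd\le d,\tag{3}$$

$$M(x')^{-1}M(x)=\mathrm{Id}+2B_{x'}(x'-x,\cdot)\qquad(x\le x'\le\nu).\tag{4}$$

### 4.2 Newton Steps and Joins

Call $x$ a *subsolution* if $0\le x\le\nu$ and $r(x)\ge0$.

**Lemma 4.2.**
1. Let $0\le x\le\nu$ and $h=h(x)\ge0$. Then $x+h$ is a subsolution, $r(x+h)=B(h,h)$, and $\lambda(x+h)\le\lambda(x)/2$.
2. Let $x,x'$ be subsolutions and $m=(x+x')/2$. Their *join* $x''=x+M(m)^{-1}r(x)$ is a subsolution with $x''\ge x$ and $x''\ge x'$.

*Proof.* By (2) and (3), $0\le z-h=B_x(z,z)\le\lambda(x)J_xd/2\le\lambda(x)d/2$. The formula for the residual follows by expansion.

For part 2, (1) gives $x''=x'+M(m)^{-1}r(x')$, so $x''$ lies above both points. It also gives $x''-x\le M(\frac{x+\nu}2)^{-1}r(x)=\nu-x$ and $r(x'')=B(x''-x,x''-x')\ge0$. ∎

### 4.3 The Flow

**Definition 4.3.** A *state* is a pair $(x,a)$ with $0\le x\le\nu$ and $0\le a\le h(x)$. We call $a$ the *active part* and put

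$$K=4B_x(a,\cdot),\qquad\Delta=Ka-a.$$

For $t\ge0$ let $\sigma=e^{-t}$, and let $y$ be the least solution of

$$y=(1-\sigma^2)a+B_x(y,y).\tag{5}$$

The *flow* for time $t$ takes $(x,a)$ to $(x+y,\ \sigma^2Ga)$, where $G=M(x+y)^{-1}M(x)$. *Freezing* a matrix $w$ with $0\le w\le a$ takes $(x,a)$ to $(x,a-w)$. A *trajectory* is a succession of flows and freezes.

By (2), $y$ exists and $y\le z(x)$. The flow multiplies $M(x)a$ by $\sigma^2$ and leaves $r(x)-M(x)a$ unchanged. Hence it replaces $h-a$ by $G(h-a)$, which is at least $h-a$ by (4). So the flow leads to a state.

More generally, suppose a trajectory starts in $(x_0,a_0)$ at time $\tau_0$ and freezes $w_j$ at time $\tau_j$ at the point $x_j$. Its state at time $\tau$ satisfies

$$\begin{aligned}M(x)a&=e^{-2(\tau-\tau_0)}M(x_0)a_0-\sum_je^{-2(\tau-\tau_j)}M(x_j)w_j,\\ r(x)-M(x)a&=r(x_0)-M(x_0)a_0+\sum_jM(x_j)w_j .\end{aligned}\tag{6}$$

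Differentiating (5) gives $\dot x=2a$, and therefore $\frac{d}{d\tau}M(x)^{-1}=KM(x)^{-1}$. The product rule now gives

$$\dot x=2a,\qquad\dot a=(K-2)a,\qquad\dot K=K^2-K+4B_x(\Delta,\cdot),\qquad\dot\Delta=(3K-2)\Delta.\tag{7}$$

In particular, flowing for time $t$ and then $t'$ is the same as flowing for time $t+t'$.

**Lemma 4.4 (Comparison).** Let two states satisfy $x\le x^\circ$ and $a\le a^\circ$. The flow preserves both inequalities, and $x^\circ(t)-x(t)$ is nondecreasing. At time $0$,

$$\pm(\Delta^\circ-\Delta)\le8\big(x^\circ(\ln2)-x(\ln2)\big).$$

*Proof.* The least solution of (5) is $\sum_{m\ge1}(1-\sigma^2)^my_m$, where $y_1=a$ and $y_m=\sum_{0<j<m}B_x(y_j,y_{m-j})$. By Lemma 4.1, $y_m\le y_m^\circ$ for all $m$. Together with (4), this gives the first claims. Taking $\sigma=1/2$ and keeping two terms shows

$$x^\circ(\ln2)-x(\ln2)\ge\tfrac34(y_1^\circ-y_1)+\tfrac9{16}(y_2^\circ-y_2).$$

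Since $\Delta=4y_2-y_1$, the last claim follows. ∎

### 4.4 Jumps

If $\Delta=0$, then the flow is a straight line and $y=2(1-\sigma)a$. The next lemma is the approximate version.

**Lemma 4.5.** Let $\gamma$ be below a suitable absolute constant. Suppose $Z\ge0$ satisfies $Z\ge(1-\gamma)a+B_x(Z,Z)$ and $\pm\Delta\le\gamma Z$. Then

$$\|a\|_Z\le\tfrac12+O(\sqrt\gamma),\qquad\|K\|_Z\le1+O(\sqrt\gamma).$$

For $\gamma^{1/3}\le\sigma\le1$, equation (5) satisfies Kantorovich's condition $\alpha\le1/8$ at $2(1-\sigma)a$ in the norm $\|\cdot\|_Z$. Newton's method converges from there to the least solution $y$, and $\|y-2(1-\sigma)a\|_Z=O(\gamma/\sigma)$.

*Proof.* Let $t=\max\{\|a\|_Z,\frac12\}$, so $t\le2$. If $t>\frac12$, then $B_x(Z,Z)\ge B_x(a,a)/t^2\ge(a-\gamma Z)/(4t^2)$. This gives $t+\frac1{4t}\le1+3\gamma$, and so $t=\frac12+O(\sqrt\gamma)$. Expanding $B_x(Z-a/t,Z-a/t)\ge0$ gives

$$\frac{KZ}{2t}\le B_x(Z,Z)+\frac{a+\Delta}{4t^2}\le(1+3\gamma)Z,$$

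which bounds $\|K\|_Z$.

Substituting $y=2(1-\sigma)a+u$ turns (5) into

$$\big(\mathrm{Id}-(1-\sigma)K\big)u=(1-\sigma)^2\Delta+B_x(u,u).\tag{8}$$

The operator on the left has an inverse of norm at most $2/\sigma$, and $\|B_x\|_Z\le1$. Hence $\alpha\le4\gamma/\sigma^2\le1/8$, and the small solution has norm at most $4\gamma/\sigma$. It is nonsingular and continuous in $\sigma$. The least solution of (5) is also continuous in $\sigma$. The two correspond at $\sigma=1$, so they correspond throughout. ∎

A *jump of length $t$* attempts to compute the flow for time $t$ as follows.

1. Perform $2q$ Newton steps on (5), starting at $2(1-\sigma)a$.
2. Use the second root instruction to pass to the limit $y$.
3. Check that $y\ge0$ and that $M(x+y)^{-1}I$ is positive definite.

The jump fails if a check fails, an inverse does not exist, or the instruction is not applicable. The machine stores $\sigma$ rather than $t$.

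Put $\ell(\gamma)=\kappa\ln\max\{2,1/\gamma\}$, where $\kappa\le1/64$ is a sufficiently small constant power of two.

**Proposition 4.6.** A successful jump returns the flow. Every jump of length at most $\ell(\|\Delta\|_{\mu-x})$ succeeds.

*Proof.* Suppose $y$ passes the checks. Its difference $w\ge0$ from the least solution satisfies $w\le f'(x+y)w$. The last check shows that $f'(x+y)$ has spectral radius below $1$, so $w=0$.

Let $Z=\mu-x$ and $\gamma=\|\Delta\|_Z$. For small $\gamma$, Lemma 4.5 applies by (2). For the remaining $\gamma$, the choice of $\kappa$ ensures $\sigma\ge0.99$. Since $\|K\|_Z\le4$ and $\gamma\le4$, the argument from (8) applies again. After $2q$ Newton steps, $\alpha\le2^{-2^{2q}}$ in the norm $\|\cdot\|_Z$. As $\varepsilon^2I\le Z\le\varepsilon^{-1}I$, the condition of the root instruction holds. The least solution passes the checks by Lemma 4.1. ∎

## 5 Following the Flow in Few Steps

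### 5.1 Stretches with Small Defect

We use a parameter $\gamma_0=1/\mathrm{poly}(n)$, which is fixed by Lemma 5.1. A *gauge* on a part of a trajectory is a function $Z(\tau)=R-x(\tau)\ge0$, with $R$ constant, such that

$$Z\ge(1-\gamma_0)a+B_x(Z,Z).$$

The *defect* in this gauge is $\gamma(\tau)=\|\Delta(\tau)\|_{Z(\tau)}$. By (2), $\mu-x$ is always a gauge.

In any gauge, $\|K\|_Z\le8$ and $-4Z\le\dot Z\le0$. So (7) gives, along the flow,

$$e^{-30t}\gamma(\tau)\le\gamma(\tau+t)\le e^{30t}\gamma(\tau).\tag{9}$$

A defect that stays moderately small is in fact extremely small most of the time.

**Lemma 5.1.** There is $\gamma_0=1/\mathrm{poly}(n)$ with the following property. Suppose the flow has defect at most $\gamma_0$ in some gauge throughout a bounded time interval. Then there is a set $\mathcal B$ of $\mathrm{poly}(n)$ times such that $\gamma(\tau)=O(e^{-\operatorname{dist}(\tau,\mathcal B)/2})$ on the interval.

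The proof is in Appendix B.

**Corollary 5.2.** If such an interval has length at most $2^{q+1}$, then every sequence in it with $\tau_{j+1}\ge\tau_j+\ell(\gamma(\tau_j))/2$ has at most $\mathrm{poly}(n)\,q$ terms.

*Proof.* Each step has length $\Omega(1+\operatorname{dist}(\tau_j,\mathcal B))$, so $O(q)$ steps cross any gap of $\mathcal B$. ∎

### 5.2 Dives

We would like to freeze something whenever the defect is large. But the gauge $\mu-x$ is unknown. We therefore first run ahead without freezing, and use the point reached as a substitute for $\mu$.

Put $\gamma_1=(\gamma_0/4)^2$ and $\gamma_2=\gamma_1^2/1100$, and let $N=\mathrm{poly}(n)\,q$ be sufficiently large. A *dive* starts at time $0$ in a state $(x_0,h(x_0))$ and has a horizon $\tau_*\le2^{q+1}$. It consists of *rounds*, each with two parts.

**Free run.** From the current state make $N$ jumps. For each, try the lengths $2^j\kappa\ln2$ for $j=0,1,\dots$, truncated at the horizon, and take the longest that succeeds. If the horizon is reached, the dive ends there. Otherwise let $T$ be the time and $R$ the point reached, and put $T'=T-\frac12\ln(1/\gamma_0)$.

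**Controlled run.** Return to the state at the start of the round. Repeat the following until time $T'$, with $Z=R-x$ and $\gamma=\|\Delta\|_Z$.

- If $\gamma\le\gamma_1$, jump by $\ell(\gamma)$.
- If $\gamma>\gamma_1$, *request* a matrix $w$ with

$$0\le w\le(a+Ka)/11\qquad\text{and}\qquad\|w\|_Z\ge\gamma_2.\tag{10}$$

  Then flow for time $\ln2$, using $1/\kappa$ short jumps, and freeze $w$.

A step that would pass $T'$ is cut off there and makes no request. The next round starts in the state reached at time $T'$.

The freeze is legal: by (4), the active part after time $\ln2$ is at least $\frac14(a+\frac38Ka)$. The trajectory of the dive consists of its controlled runs and its last free run. How requests are answered is the subject of §6.

**Theorem 5.3.** There is $N_0=\mathrm{poly}(n)$ such that, whatever answers satisfying (10) are supplied, a dive accepts fewer than $N_0$ answers and takes $\mathrm{poly}(n,q)$ steps.

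*Proof.* **First step: $R-x$ is a gauge.** Consider a controlled run. Lemma 4.4 gives $Z=R-x\ge0$. Let $F=\sum_jM(x)^{-1}M(x_j)w_j$, summed over the freezes made so far in this run. By (4), each term is at least $w_j$. Applying (6) to both runs gives

$$M(x)^{-1}\big(r(x)-r(R)\big)\ge\big(1-e^{-2(T-\tau)}\big)(a+F).$$

The left side equals $Z-B_x(Z,Z)$. So for $\tau\le T'$,

$$Z\ge(1-\gamma_0)(a+F)+B_x(Z,Z).\tag{11}$$

Since $Z\le\mu-x$, all jumps of the controlled run succeed.

**Second step: a controlled run is short.** By (11), $\sum_jw_j\le2Z$. As $Z$ decreases, (10) and Lemma 2.1 allow at most $2k/\gamma_2$ freezes in the run.

Call the time intervals spent in the case $\gamma>\gamma_1$ *busy*. Outside them, (9) bounds the defect by $\sqrt{\gamma_1}=\gamma_0/4$. Corollary 5.2 therefore bounds the number of jumps.

**Third step: there are few rounds.** Consider a round whose free run $x^\circ$ does not reach the horizon. Let $x$ be its controlled run, and put $D=x^\circ-x$ and $\theta=\gamma_0/32$. By Lemma 4.4, $D$ is nonnegative and nondecreasing. We claim that

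$$\|D(T')\|_{\mu-x(T')}>\theta.\tag{12}$$

Suppose not. Let $[\tau,\tau+\ln2]$ lie in the controlled run and avoid the busy intervals. At time $\tau$ we have $\pm(\Delta^\circ-\Delta)\le8\theta(\mu-x)$ by Lemma 4.4, and also $\mu-x^\circ\ge(1-\theta)(\mu-x)$. Hence

$$\|\Delta^\circ\|_{\mu-x^\circ}\le\frac{\gamma_0/4+8\theta}{1-\theta}\le\gamma_0.$$

So the free run has defect at most $\gamma_0$ outside $\mathrm{poly}(n)$ intervals of total length $\mathrm{poly}(n)$. By Proposition 4.6, each of its jumps has length at least $\frac12\ell(\|\Delta^\circ\|_{\mu-x^\circ})$. Corollary 5.2 now bounds the number of these jumps by $\mathrm{poly}(n)\,q$, independently of $N$. For sufficiently large $N$ this is a contradiction, which proves (12).

Let $X_j$ be the flow from the start of round $j$, continued without freezing. By Lemma 4.4, $X_j-X_{j+1}$ is nondecreasing after the end of round $j$. At the end of $m$ complete rounds,

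$$\sum_{j\le m}(X_j-X_{j+1})=X_1-x\le\mu-x.$$

By (12), every term has norm above $\theta$ relative to $\mu-x$. Lemma 2.1 gives $m\le k/\theta$. ∎

## 6 Choosing What to Freeze

Fix a subsolution $x_0$. In this section $h,z,J,\lambda$ refer to $x_0$, and $B_0=B_{x_0}$. In the analysis we assume $\lambda>0$. Define

$$V=\{z\}\cup\{2B_0(u,u'):\pm u\le z,\ \pm u'\le z\},\qquad\Gamma=\Gamma(x_0)=\frac1\lambda\max_{v\in V}\|(\mathrm{Id}-J)v\|_d .$$

By (2) and (3), each $v\in V$ satisfies $\pm v\le2z$ and $\|v\|_d\le\lambda$. Also $(\mathrm{Id}-J)z=2h-z$. So a small $\Gamma$ says in particular that the Newton step is about half the error, as measured by $d$.

**Theorem 6.1.** There are $P=\mathrm{poly}(n)$ and a procedure, called a *phase*, with the following properties. In $\mathrm{poly}(n,q)$ steps it computes a subsolution $\hat x\ge x_0$ and returns $x^+=\hat x+h(\hat x)$. If $\sigma=2^{-2^j}$ with $P\le2^j\le2^{q+1}$, and $\Gamma\le\sigma^P$, then $\lambda(x^+)\le6\sigma\lambda$.

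The proof needs three lemmata. The first shows that any remaining error is detected by a functional whose values are approximate eigenvalues of computable operators. The second lists all such functionals. The third shows that a dive reduces the error seen by one of them, as long as the functional is small on the frozen matrices.

### 6.1 Functionals That Detect the Error

For $u\in\mathbb S$, let $T(u)$ be the operator $v\mapsto2B_0(u,4B_0(h,v))$. Let $\Theta(u)$ be the set of real eigenvalues of $\frac12(T(u)\otimes\mathrm{Id}+\mathrm{Id}\otimes T(u))$. This set is computable, has at most $n^2$ elements, and contains the real part of every eigenvalue of $T(u)$.

**Lemma 6.2.** Let $\Gamma\le1$, and let $0\le u_0\le z$ satisfy $\|Ju_0\|_d>4\sigma\lambda$. Then there is a positive functional $\chi$ with $\chi(u_0)>2\sigma$ such that, for all $u$ with $\pm u\le z$,

$$\chi(z)=1,\qquad\chi(\lambda d)\le1/\sigma,\qquad|\chi(Ju)-\chi(u)|\le\Gamma/\sigma,\tag{13}$$

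$$\operatorname{dist}(\chi(u),\Theta(u))=O(\sqrt n)\,(n\Gamma/\sigma^3)^{1/(2n)}.\tag{14}$$

*Proof.* We make quantitative the classical argument that extreme states of a commutative algebra are multiplicative.

Let $\mathcal X$ be the compact convex set of positive functionals $\xi$ with $\xi(\lambda d)\le1$. Put $\|\xi\|_*=\max_{v\in V}|\xi(v)|$, which is at most $1$ on $\mathcal X$. By John's theorem there is a Euclidean seminorm with $\|\xi\|_*\le\|\xi\|_2\le\sqrt n\|\xi\|_*$.

Let $\omega=\|Ju_0\|_d/\lambda$, and choose $\xi\in\mathcal X$ maximizing

$$\Psi(\xi)=\xi(Ju_0)+\frac{\omega}{2n}\|\xi\|_2^2.$$

The maximum is at least $\omega$, so $1\ge\xi(Jz)\ge\xi(Ju_0)\ge\omega/2>2\sigma$. Define $\chi=\xi J/\xi(Jz)$. Then $\chi(u_0)>2\sigma$, and (13) follows from (3) and $Ju\in V$.

Now let $0\le u\le z$. The positive functionals $\xi_1=2\xi B_0(u,\cdot)$ and $\xi_2=2\xi B_0(z-u,\cdot)$ sum to $\xi J\in\mathcal X$. With $t=\xi_1(\lambda d)$ we can write $\xi_1=t\zeta_1$ and $\xi_2=(1-t)\zeta_2$, where $\zeta_1,\zeta_2\in\mathcal X$. Since $\|\xi J-\xi\|_*\le\Gamma$,

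$$\Psi(\xi)-2\Gamma\le\Psi(\xi J)\le\Psi(\xi)-\frac{\omega}{2n}\,t(1-t)\|\zeta_1-\zeta_2\|_2^2.$$

As $\xi_1-t\,\xi J=t(1-t)(\zeta_1-\zeta_2)$, we obtain $\|\xi_1-t\,\xi J\|_*\le\delta$, where $\delta=\sqrt{n\Gamma/\sigma}\ge\Gamma$. Evaluating at $z$ gives $|\chi(u)-t|\le\delta/\sigma$.

Let $\pm v\le z$ and $v'=4B_0(h,v)$. Then $v'\in2V$ and $T(u)v\in4V$. Moreover $v'-Jv=2B_0(2h-z,v)$ has $d$-norm at most $\Gamma\lambda$. Hence, with error $O(\delta)$ at each step,

$$\xi(JT(u)v)\approx\xi(T(u)v)=\xi_1(v')\approx t\,\xi(Jv')\approx t\,\xi(v')\approx t\,\xi(Jv).$$

It follows that $|\chi(T(u)v)-\chi(u)\chi(v)|\le\beta$, where $\beta=O(\delta/\sigma)$. Writing $u=\frac{z+u}2-\frac{z-u}2$ extends this to $\pm u\le z$.

On $\mathbb S_z$, the functional $\chi$ has norm $1$ and the operator $T(u)-\chi(u)\mathrm{Id}$ has norm at most $9$. In a Euclidean norm given by John's theorem, the operator has largest singular value at most $9\sqrt n$ and smallest singular value at most $\sqrt n\beta$. The resulting bound on its determinant gives an eigenvalue of modulus $O(\sqrt n)\beta^{1/n}$. This proves (14). ∎

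### 6.2 Listing the Functionals

**Lemma 6.3.** Given $u_1,\dots,u_m\in\mathbb S$ and $\delta>0$, one can compute in $\mathrm{poly}(m,n)$ steps a list of at most $n^2$ vectors in $\mathbb R^m$ with the following property. Let $\chi$ be any linear functional with $\operatorname{dist}(\chi(u),\Theta(u))\le\delta\sum_j|t_j|$ for all $u=\sum_jt_ju_j$. Then some listed vector is within $2^{\mathrm{poly}(m,n)}\delta$ of $(\chi(u_1),\dots,\chi(u_m))$ in every coordinate.

*Proof.* We add one coordinate at a time. Suppose we have a list for $j-1$ coordinates with error $\delta'\ge\delta$. Extend each of its vectors by each element of $\Theta(u_j)$. Regard a vector $p$ as the polynomial $p(t)=\sum_{l\le j}p_lt^{l-1}$.

Keep only those $p$ for which $p(t)$ is within $C\delta'$ of $\Theta(\sum_{l\le j}t^{l-1}u_l)$ at every test point $t=1,\dots,mn^4$. With $C=2m(mn^4)^m$, a vector within $\delta'$ of the values of $\chi$ survives.

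By Lagrange interpolation there is $C'=2^{\mathrm{poly}(m,n)}$ such that two of these polynomials that are $2C\delta'$-close at $m$ test points have $C'\delta'$-close coefficients. Select a maximal family of survivors with pairwise distances above $C'\delta'$. It has error at most $(C'+1)\delta'$.

If the family had $n^2+1$ members, then at some test point their values would differ pairwise by more than $2C\delta'$. They would be close to $n^2+1$ different elements of one set $\Theta(u)$, which is impossible. ∎

### 6.3 The Effect of a Dive

**Lemma 6.4.** Let $\chi$ be a positive functional satisfying (13). Consider a dive from $(x_0,h)$ with horizon $\ln(1/\sigma)$, and let $W$ be the sum of the matrices frozen so far.
1. At a request there is $U\ge0$ with $\pm\Delta\le U$ and $\chi(U)\le8\sigma^{-2}\chi(W)+11\sigma^{-9}\Gamma$.
2. At the horizon, $\chi(\nu-x)\le\sigma+\sigma^{-2}\chi(W)+3\sigma^{-3}\Gamma$.

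*Proof.* Let $x^\circ$ be the flow from $(x_0,h)$ without freezing. Write $x^\circ=x_0+y^\circ$, $x=x_0+y$ and $D=y^\circ-y\ge0$. From (2) and (5), $y^\circ\le(1-e^{-2\tau})z$.

By (1) and (6), $D-B_0(y+y^\circ,D)$ is a combination, with coefficients in $[0,1]$, of the matrices $M(x_0)^{-1}M(x_j)w_j$. Each of these is at most $w_j$. Thus $D\le W+(1-\sigma^2)JD$ up to the horizon, and (13) gives

$$\chi(D)\le\sigma^{-2}\big(\chi(W)+\Gamma/\sigma\big).\tag{15}$$

For part 1, we have $\Delta^\circ(0)=B_0(2h-z,2h+z)-(2h-z)$, which has $d$-norm at most $3\Gamma\lambda$. By (3), $\|K\|_d\le2$ in every state. So (7) gives $\|\Delta^\circ(\tau)\|_d\le3\sigma^{-8}\Gamma\lambda$. By Lemma 4.4 we may take

$$U=8D(\tau+\ln2)+3\sigma^{-8}\Gamma\lambda d,$$

and (13) and (15) give the bound.

For part 2, let $u=y^\circ-(1-\sigma)z$ at the horizon. Then

$$u=\sigma(1-\sigma)(2h-z)+B_0\big(y^\circ+(1-\sigma)z,\ u\big).$$

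Hence $\|u\|_d\le\sigma\Gamma\lambda+(1-\sigma/2)\|u\|_d$, so $\|u\|_d\le2\Gamma\lambda$. Now apply $\chi$ to $\nu-x=\sigma z-u+D$. ∎

### 6.4 A Phase

*Proof of Theorem 6.1.* For each $\sigma=2^{-2^j}$ with $0\le j\le q+1$, we run the following search. Put

$$\eta_m=\sigma^{4(N_0+1-m)}\qquad(0\le m\le N_0).$$

Start a dive from $(x_0,h)$ with horizon $\ln(1/\sigma)$, and suspend it at its first request. The search has stages $m=0,\dots,N_0-1$. At stage $m$ there are at most $n^2$ suspended dives, each of which has accepted $m$ answers. A stage has two steps.

**Step 1.** For each suspended dive let $L=(a+Ka)^{1/2}$. Its *test matrices* are its frozen sum $W$ and the matrices $LEL/5$, where $E$ ranges over the symmetrized matrix units $\frac12(e_le_{l'}^\top+e_{l'}e_l^\top)$. Every test matrix $u$ satisfies $\pm u\le z$, because $W\le h(x)-a\le z$ and $a+Ka\le5z$.

Apply Lemma 6.3 to the test matrices of all suspended dives together, with $\delta$ chosen so that the resulting error is $\eta_0/(5k)$. Write a functional as $\chi(u)=\operatorname{tr}(Hu)$. Each listed vector provides, for each dive, a guess for $\chi(W)$ and a symmetric guess $\tilde H$ for $LHL$.

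**Step 2.** For each listed vector, choose one dive whose guessed $\chi(W)$ is at most $2\eta_m$, if there is one. Let $\Pi$ be the spectral projector of its $\tilde H$ for the eigenvalues below $\eta'=\sigma^{-3}\eta_m$, and put

$$w=L\Pi L/11.$$

If $w$ satisfies (10), give it to a copy of this dive, and run the copy until it ends or makes another request. The copies that make a request form the next stage.

Finally, apply a Newton step to the end point of every dive that has ended, in any of the searches. Let $\hat x$ be the iterated join of the results and $x_0$. By Theorem 5.3 and Lemma 6.3, all this takes $\mathrm{poly}(n,q)$ steps.

**Analysis.** Let $\sigma\le2^{-P}$ and $\Gamma\le\sigma^P$, and put $\hat z=\nu-\hat x$. Suppose, for a contradiction, that $\|J\hat z\|_d>4\sigma\lambda$. Take $\chi$ from Lemma 6.2 with $u_0=\hat z$.

For a sufficiently large polynomial $P$, we have $\sigma^{-7}\Gamma\le\eta_0$, and (14) implies the hypothesis of Lemma 6.3 at every stage. So at every stage one listed vector is *accurate*: it has error at most $\eta_0$ for each $\chi(W)$ and, in the spectral norm, for each $LHL$.

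We claim that at stage $m$ either a dive has already ended with $\chi(W)\le\sigma^4$, or a suspended dive has $\chi(W)\le\eta_m$. This holds for $m=0$. Assume that the second alternative holds at stage $m$. The accurate vector then chooses some dive, and that dive has $\chi(W)\le3\eta_m$. By Lemma 6.4, $\pm\Delta\le U$ with $\chi(U)\le35\sigma^{-2}\eta_m$.

We check that the answer is accepted. Since $\pm\Delta\le L^2$, we can write $\Delta=L\hat\Delta L$ with $\pm\hat\Delta\le I$. Let $v$ be a unit vector with $\Pi v=0$. Then $v=\tilde H\zeta$ for some $\zeta$ with $|\zeta|\le1/\eta'$. The vector $v'=LHL\zeta$ is within $\sigma^3$ of $v$, and $\zeta^\top LHL\zeta\le2/\eta'$. The spectral norm of $H^{1/2}\Delta H^{1/2}$ is at most $\chi(U)$, so

$$|v'^\top\hat\Delta v'|=|\zeta^\top LH\Delta HL\zeta|\le2\chi(U)/\eta'=O(\sigma).$$

Hence $|v^\top\hat\Delta v|\le t$, where $t=\gamma_1/24$, if $P$ is large. Splitting vectors along $\Pi$ gives $\pm\hat\Delta\le2tI+(2/t)\Pi$. By (11), $\|L^2\|_Z\le6$, and so

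$$\gamma_1<\|\Delta\|_Z\le12t+(22/t)\|w\|_Z.$$

This gives $\|w\|_Z\ge\gamma_2$, so (10) holds. The new frozen sum has $\chi$-value at most $3\eta_m+k(\eta'+\eta_0)\le\eta_{m+1}\le\sigma^4$. This proves the claim.

No dive accepts $N_0$ answers. Therefore some dive ends at a point $x$ with $\chi(W)\le\sigma^4$. Since $\hat x\ge x$, Lemma 6.4 gives $\chi(\hat z)\le2\sigma$, contradicting the choice of $\chi$.

So $\|J\hat z\|_d\le4\sigma\lambda$. Put $z^+=\nu-x^+\le\hat z$ and $\hat h=h(\hat x)\le\hat z$. From $r(x^+)=B(\hat h,\hat h)$, (2) and (3),

$$z^+=Jz^++B_0(\hat h,\hat h)-B_0(z^+,z^+)\le\tfrac32J\hat z.$$

Thus $\lambda(x^+)\le6\sigma\lambda$. ∎

## 7 The Number of Phases

Let $x_0=0$, and let $x_{t+1}$ be the result of a phase applied to $x_t$. Write $z_t,\lambda_t,J_t,B_t,\Gamma_t,V_t$ for the objects belonging to $x_t$.

**Theorem 7.1.** We have $\lambda_t\le1$ after $\mathrm{poly}(n)\,q^2$ phases.

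The key fact is that, seen from an earlier iterate, the quadratic term is negligible at all but a few scales.

**Lemma 7.2.** Let $0\le y\le z_t$ and $y\le\rho d$. Suppose that $d^{-1}z_t$ has no eigenvalue in $(\rho/\Lambda,\rho\Lambda)$, where $\Lambda>1$. Then $B_t(y,y)\le(2\rho/\Lambda)\,d$.

*Proof.* After a congruence we may assume $d=I$. Let $\Pi$ be the spectral projector of $z_t$ for the eigenvalues at least $\rho\Lambda$, and let $\Pi'=I-\Pi$. Then

$$y\le2\Pi y\Pi+2\Pi'y\Pi'\le2\rho\Pi+2\Pi'z_t\Pi'\le\frac2\Lambda(z_t+\rho d).$$

By (3), both $B_t(y,z_t)$ and $B_t(y,\rho d)$ are at most $\rho B_t(z_t,d)\le\rho d/2$. ∎

*Proof of Theorem 7.1.* Consider only the indices $t$ with $\lambda_{t+1}>1$, and let $g_t=\log_2(\lambda_t/\lambda_{t+1})$. By Lemma 4.2 and $\lambda_0\le1/\varepsilon$, we have $1\le g_t\le2^q$.

Apply Theorem 6.1 with the least $j$ for which $2^j\ge\max\{P,g_t+3\}$. Its conclusion is false for this $j$, so its hypothesis on $\Gamma_t$ fails. Hence

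$$\Gamma_t\ge2^{-P_1g_t}\qquad\text{for some }P_1=\mathrm{poly}(n).\tag{16}$$

Call $t\ge1$ *regular* if $g_{t-1}\le2g_t$. At most $q$ consecutive indices $t\ge 1$ can be irregular. It therefore suffices to show, for each $g\in\{1,2,4,\dots,2^q\}$, that the set $\mathcal T$ of regular indices with $g\le g_t<2g$ has $\mathrm{poly}(n)$ elements.

For $t\in\mathcal T$ put $\rho_t=2^{4g}\lambda_t$, so that $z_{t-1}\le\rho_td$. These numbers fall by a factor of at least $2^g$ from one element of $\mathcal T$ to the next. Let $\Lambda=2^{P_2g}$, where $P_2=\mathrm{poly}(n)$ is chosen below.

Scan $\mathcal T$ in increasing order. Select $t$ unless, for some previously selected $t'$, an eigenvalue of $d^{-1}z_{t'}$ lies in $(\rho_t/\Lambda,\rho_t\Lambda)$. Each eigenvalue excludes at most $2P_2+1$ indices. So if $|\mathcal T|>n+nk(2P_2+1)$, then $n+1$ indices are selected. We show that this is impossible.

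For each selected $t$, choose $v_t\in V_t$ and a functional $\xi_t$ of norm $1$ with respect to $\|\cdot\|_d$, such that $\xi_t((\mathrm{Id}-J_t)v_t)=\Gamma_t\lambda_t$. The $(n+1)\times(n+1)$ matrix

$$C_{t't}=\xi_{t'}\big((\mathrm{Id}-J_{t'})v_t\big)/\lambda_t$$

has rank at most $\dim\mathbb S=n$. By (3), its entries have modulus at most $2$. By (16), its diagonal entries are at least $2^{-2P_1g}$.

Next we bound the entries with $t'<t$. If $v_t=z_t$, then $M(\nu)v_t=r(x_t)-B(z_t,z_t)$, and $0\le r(x_t)\le B(z_{t-1},z_{t-1})$ because a phase ends with a Newton step. If $v_t=2B_t(u,u')$, then $M(\nu)v_t=2B(u,u')-2B(z_t,v_t)$. In both cases

$$\pm M(\nu)v_t\le6B(z_{t-1},z_{t-1}).$$

Apply $M(x_{t'})^{-1}$, and use (3) and Lemma 7.2 with $y=z_{t-1}\le z_{t'}$. This gives $|C_{t't}|\le12\cdot2^{4g}/\Lambda$.

Every term of $\det C$ other than the diagonal product contains an entry with $t'<t$. Thus

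$$|\det C|\ge2^{-2(n+1)P_1g}-(n+1)!\cdot2^n\cdot12\cdot2^{(4-P_2)g}.$$

For a sufficiently large polynomial $P_2$ this is positive, contradicting the bound on the rank. ∎

*Proof of Theorem 3.1.* Suppose first that $f$ is feasible. Run the number of phases given by Theorem 7.1. The result satisfies $0\le x\le\mu$ and $\mu-x\le2d$, so $|\mu-x|\le2^{-i-1}$. Lemma 2.4 transfers the computation to an arithmetic machine.

To decide feasibility, Fact 2.3 provides $R=2^{2^{\mathrm{poly}(s)}}$ such that $\operatorname{tr}\mu\le R$ for every feasible system of size $s$. If $f$ is infeasible, then the minimum of $|f(x)-x|$ on the compact set $\{x\ge0:\operatorname{tr}x\le R\}$ is positive. By Fact 2.3 it exceeds a known bound $\delta=2^{-2^{\mathrm{poly}(s)}}$.

Run the root machine with a precision that guarantees $|f(x)-x|\le\delta$ on feasible inputs. Reject if it exceeds its time bound or meets an undefined operation. Otherwise accept exactly when its output satisfies $x\ge0$, $\operatorname{tr}x\le R$ and $|f(x)-x|\le\delta$. This test is correct, and Lemma 2.4 applies to it. ∎

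*Proof of Corollary 3.2.* By Fact 2.3, the difference between a rational linear function of $\mu$ and a rational number is either zero or at least $2^{-2^{\mathrm{poly}(s)}}$ in modulus, where $s$ now includes the query. Theorem 3.1 reaches this precision in polynomially many steps. So the problems lie in $\mathrm P^{\mathrm{PosSLP}}$. By §2.4, this covers termination of quantum pushdown systems. Both termination problems are PosSLP-hard already for $D=1$ [EY09]. ∎

## 8 Conclusions

Least fixed points of semidefinite systems can be computed to exponentially many bits in polynomially many arithmetic operations. The exponential behaviour found in [EKL10] is therefore a property of Newton's method and not of the problem. Termination of recursive programs has the same complexity, that of PosSLP, with or without an explicitly represented quantum register.

The result concerns the unit-cost model. A polynomial bound on bit complexity would put PosSLP in P. The degree of our polynomial is large, and we do not propose the algorithm for practical use.

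Two questions remain. Can the cone of semidefinite matrices be replaced by an arbitrary convex cone? The main obstacle is the spectral splitting in §6.4. And is there a simple iteration with the same guarantee, without the search over several dives?

## A Proof of Lemma 2.4

We may assume that real roots are requested only for monic squarefree polynomials whose discriminant has been computed. This can be arranged with polynomially many extra operations.

List all numbers produced by the run. Each instruction imposes polynomial equations on its outputs and, once the earlier values are fixed, its outputs are an isolated solution of these equations. So the whole list is an isolated point of a real algebraic set with a description of size $\mathrm{poly}(S)$. The isolated points form a finite set, definable with a bounded number of quantifier blocks. By Fact 2.3 there is $R=2^{2^{\mathrm{poly}(S)}}$ such that every nonzero number in the run has modulus between $1/R$ and $R$.

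It follows that each instruction is $R^{\mathrm{poly}(S)}$-Lipschitz within distance $R^{-\mathrm{poly}(S)}$ of its actual input. For division this is clear. For real roots, the bound on the discriminant separates the roots from each other, and hence the nonreal roots from the real axis. For the second root instruction, perturbed inputs satisfy $|c|\,|Q|\le1/7$, so the solution is the fixed point of a uniform contraction.

Both root instructions can be approximated to error $2^{-2^p}$ in $\mathrm{poly}(S,p)$ rational operations. For the second, use Newton's method. For the first, use Renegar's theorem [Ren87]: all roots of a polynomial of degree $m$ whose roots have modulus at most $R'$ can be approximated to error $\delta$ with $O(m^2\log m\,\log\log(R'/\delta)+m^3\log m)$ operations.

With $p=\mathrm{poly}(S,\log i)$ large enough, the accumulated error stays below $\min\{2^{-i},1/(4R)\}$ and within all the neighbourhoods above. Each sign, including zero, is then found by comparing the approximation with $\pm1/(2R)$. ∎

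## B Proof of Lemma 5.1

The range of $Z$ is constant in time, and we restrict all operators to $\mathbb S_Z$. Norms refer to the current $Z$ unless indicated otherwise. We choose three inverse polynomials in $n$, in this order: $\omega_0=c/n^4$ with a small constant $c$, then a sufficiently small $\rho$, and finally $\gamma_0=\rho^C$ with a large constant $C$.

We show that $K$ is nearly a projection at most times, and that $\Delta$ then splits into a growing and a decaying part.

**First step: the form of $K$.** Consider a time at least $\ln(1/\rho)$ after the start of the interval. Let the subscript $0$ refer to the time $\ln(1/\rho)$ earlier. We have $\rho^4Z_0\le Z\le Z_0$. By Lemma 4.5,

$$x-x_0=2(1-\rho)a_0+u,\qquad\|u\|_{Z_0}=O(\gamma_0/\rho).$$

Write $\approx$ for equality up to $O(\sqrt{\gamma_0})\,\rho^{-O(1)}$, which is negligible when $C$ is large. The operator $G$ of Definition 4.3 satisfies $G\approx(\mathrm{Id}-(1-\rho)K_0)^{-1}$. Since $K_0a_0\approx a_0$, we get $a=\rho^2Ga_0\approx\rho a_0$. Hence

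$$K=4GB_{x_0}(a,\cdot)\approx\rho\,\big(\mathrm{Id}-(1-\rho)K_0\big)^{-1}K_0.$$

Applying $K_0$ to $Z=Z_0-2(1-\rho)a_0-u$ and using Lemma 4.5 gives $K_0Z\le Z+O(\sqrt{\gamma_0})Z_0$. So $K_0\approx\hat K$ for an operator $\hat K$ with $\|\hat K\|\le1$ in the current norm. Put

$$S=\frac{1-\rho}\rho(\mathrm{Id}-\hat K),\qquad Q=(\mathrm{Id}+S)^{-1}.$$

Then $\|t(t+S)^{-1}\|\le1$ for all $t>0$, and the eigenvalues of $S$ have nonnegative real part. Also $K\approx Q\hat K=Q-\frac\rho{1-\rho}(\mathrm{Id}-Q)$, so $\|K-Q\|=O(\rho)$.

Let $\omega=\operatorname{tr}(K-K^2)$. Every eigenvalue $p$ of $Q$ satisfies $|p-\frac12|\le\frac12$, and therefore $\operatorname{Re}\,p(1-p)\ge2|p(1-p)|^2$. Summing over the eigenvalues gives

$$2\sum_p|p(1-p)|^2\le\omega+O(n\rho).\tag{17}$$

**Second step: if $\omega\le\omega_0$, then $\|K-K^2\|\le10^{-3}$.** By (17), every eigenvalue of $S$ has modulus at most $\delta$ or at least $1/\delta$, where $\delta=O(\sqrt{\omega_0})$. For a functional $\xi$ and a matrix $v$, both of norm $1$, consider

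$$\varphi(t)=\xi\big(t^2(t^2+S)^{-1}v\big).$$

This rational function is bounded by $1$ on the real line. It has at most $2n$ poles $t_j$, counted with multiplicity, each of modulus at most $\sqrt\delta$ or at least $1/\sqrt\delta$.

In either half-plane, multiply $\varphi$ by the factors $(t-t_j)/(t-\bar t_j)$ for the poles lying there, and apply the maximum principle. On the annulus $1/\Lambda\le|t|\le\Lambda$ this gives

$$|\varphi(t)|\le\left(\frac{1+\Lambda\sqrt\delta}{1-\Lambda\sqrt\delta}\right)^{2n}\le2,$$

where $\Lambda$ is a large constant and $c$ is chosen small in terms of it. Cauchy's estimates for the Laurent coefficients yield $|\varphi'(1)|=O(1/\Lambda)$. Since $\varphi'(1)=2\xi((Q-Q^2)v)$, the claim follows.

**Third step: $\omega>\omega_0$ is rare.** By (7),

$$\tfrac d{d\tau}\operatorname{tr}K=-\omega+O(n\gamma_0).$$

Whenever this derivative is nonnegative, (17) places $\operatorname{tr}K$ within $\delta'=O(n\sqrt{n\rho})$ of an integer. So $\operatorname{tr}K$ cannot cross any other value upwards, and it never increases by more than $2\delta'$ between two times.

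By (7), $\omega$ is $O(n)$-Lipschitz. Thus a time with $\omega>\omega_0$, at least one unit before the end of the interval, is followed within one unit by a drop of $\Omega(\omega_0^2/n)$ in $\operatorname{tr}K$. Choose $\rho$ so that this drop exceeds $4\delta'$. As $|\operatorname{tr}K|=O(n)$, the times with $\omega>\omega_0$ can be covered by $\mathrm{poly}(n)$ unit intervals.

Add unit intervals covering the first $\ln(1/\rho)$ units and the last unit of time. Let $\mathcal B$ be the set of endpoints of all these intervals.

**Fourth step: decay between the points of $\mathcal B$.** On each remaining interval, $\|K-K^2\|\le10^{-3}$. By (7),

$$\tfrac d{d\tau}(K\Delta)=K\Delta+E,\qquad\tfrac d{d\tau}(\Delta-K\Delta)=-2(\Delta-K\Delta)-E,$$

where $E=4(K^2-K)\Delta+4B_x(\Delta,\Delta)$ has norm at most $\gamma/100$.

Let $\alpha=\|K\Delta\|$ and $\beta=\|\Delta-K\Delta\|$, so that $\gamma\le\alpha+\beta$. By Lemma 4.5, $-1.1Z\le\dot Z\le0$. Hence, almost everywhere,

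$$\dot\alpha\ge\alpha-\gamma/100,\qquad\dot\beta\le-0.9\beta+\gamma/100.$$

The function $\psi=\alpha-\beta$ therefore satisfies $\dot\psi\ge\frac12\max\{\gamma,|\psi|\}$, and also $|\psi|\le1$. A positive value of $\psi$ grows exponentially forwards in time, and a negative value grows exponentially in modulus backwards in time. So

$$|\psi(\tau)|\le e^{-\operatorname{dist}(\tau,\mathcal B)/2}.$$

If $\operatorname{dist}(\tau,\mathcal B)\ge1$, then $\int_\tau^{\tau+1}\gamma\le2(\psi(\tau+1)-\psi(\tau))$, and (9) turns this into the required bound on $\gamma(\tau)$. For the other times the bound is trivial. ∎
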